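\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Rt}{\mathbb R^2}
\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\osc}{osc}

\title{Inviscid limit of the Navier--Stokes equations\\ for vortex-wave data without separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the vanishing-viscosity limit of planar Navier--Stokes flows whose initial vorticity is the sum of finitely many point vortices and a bounded, integrable background. The background may overlap the vortices. On every time interval free of collisions, each viscous core stays close in $L^1$ to a Lamb--Oseen vortex, and the background converges strongly, along subsequences, to a solution of the vortex-wave system. If the background has a logarithmic modulus of continuity at the initial vortex positions, we prove that this solution is unique, and that the velocities and vortex positions converge at an algebraic rate. This covers every H\"older continuous background; uniqueness was open even for smooth data with nonzero gradient at a vortex. For smooth backgrounds that vanish near the vortices, we obtain the rate $\nu t$ for any number of vortices.
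\end{abstract}

\section{Introduction}

A strong vortex is seldom surrounded by irrotational fluid. A cyclone drifts through a gradient of planetary vorticity, and a coherent vortex in a turbulent layer winds weaker filaments around itself. At large Reynolds number one would like to replace each core by a point and to neglect viscosity. The obstacle is that a point vortex shears the nearby fluid at an unbounded rate. For this reason, justifications of the inviscid model have so far required the ambient vorticity to vanish next to the vortex.

The model is the vortex--wave system of Marchioro and Pulvirenti \cite{MP}. For $N$ vortices with circulations $\alpha_k\neq0$ and distinct initial positions $z_k^0$, it reads
\begin{equation}\label{VW}
\left\{
\begin{aligned}
&\partial_t\w^E+\Bigl(v^E+\sum_k\alpha_kK(x-z_k)\Bigr)\cdot\nabla\w^E=0,\qquad v^E=K\star\w^E,\\
&\dot z_k=v^E(t,z_k)+\sum_{j\ne k}\alpha_jK(z_k-z_j),\\
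&\w^E|_{t=0}=\w_0^E,\qquad z_k(0)=z_k^0,
\end{aligned}
\right.
\end{equation}
where $K(x)=x^\perp/(2\pi|x|^2)$. We take $\w_0^E\in L^1\cap L^\infty(\Rt)$ throughout. A \emph{solution} on $[0,T]$ is understood in the Lagrangian sense of \cite{MP}: the points $z_k(t)$ remain distinct, and $\w^E(t)=\w_0^E\circ\Phi_t^{-1}$, where $\Phi_t$ is the measure-preserving flow of the total velocity off the vortices. Solutions exist until a collision, and for all time if the $\alpha_k$ have the same sign. For $N=1$, every distributional solution bounded in $L^1\cap L^\infty$ is of this form \cite{LM}.

The corresponding viscous problem is
\begin{equation}\label{NS}
\partial_t\w^\nu+u^\nu\cdot\nabla\w^\nu=\nu\Delta\w^\nu,\qquad u^\nu=K\star\w^\nu,\qquad
\w^\nu|_{t=0}=\w_0^E+\sum_k\alpha_k\delta_{z_k^0}.
\end{equation}
It is globally well posed \cite{GG}. Nguyen and Nguyen \cite{NN} derived \eqref{VW} from \eqref{NS} for short times, and T.~T.~Nguyen \cite{Ng} recently did so on every finite interval. Both works treat one vortex and a smooth, compactly supported background that vanishes near it.

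In this paper we allow any number of vortices, and we remove the assumptions of smoothness, compact support and separation. To identify the limit of the whole family $\w^\nu$, we also prove a new uniqueness theorem for \eqref{VW}.

\subsection{Related results}

Without point vortices, strong convergence of the vorticity in the Yudovich class was proved on the torus by Constantin, Drivas and Elgindi \cite{CDE}, using stochastic flows. Without a background, Marchioro \cite{Ma} and Ceci and Seis \cite{CS} proved concentration near point-vortex trajectories, and Gallay \cite{Ga} showed that each core is close to a Lamb--Oseen vortex. Longer time scales have been reached for special configurations \cite{DG,DD}, and the approach to a self-similar collapse is studied in \cite{Ng2}. Donati and Gallay \cite{DoG} treat a vortex in a prescribed smooth flow. The profile estimates in these works rest on asymptotic expansions, which need a smooth ambient velocity near the core.

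For the inviscid system, existence with an $L^p$ background, $p>2$, is proved in \cite{LMN}. Bjorland \cite{Bj} obtained weak solutions as subsequential limits of Euler flows. Uniqueness holds when the background is constant near the vortex \cite{St,LM}. The best previous result is due to Meyer \cite{Me}, who assumes
\[
|\w_0^E(x)-c|\lesssim|x-z^0|^{a}\qquad\text{for some }a>2 .
\]
He raises the problem of reaching $a=1$, so as to include Lipschitz data, and suggests that the fast rotation should produce further cancellations. We confirm this, and reach every $a>0$.

\subsection{Main results}

As in \cite{GG,Ga,Ng}, we write $\w^\nu=\w^{E,\nu}+\sum_k\alpha_k\rho_k$. Each component solves $\partial_tf+u^\nu\cdot\nabla f=\nu\Delta f$, with data $\w^{E,\nu}(0)=\w_0^E$ and $\rho_k(0)=\delta_{z_k^0}$. Set
\[
v^{E,\nu}=K\star\w^{E,\nu},\qquad \Gamma_{s,a}(x)=\frac1{4\pi s}e^{-|x-a|^2/4s}.
\]
Our hypothesis concerns only the $N$ initial positions: there are constants $c_k$ and $C$ such that
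\begin{equation}\label{H}
|\w_0^E(x)-c_k|\le\frac{C}{\log(1/|x-z_k^0|)}\qquad\text{for a.e. }|x-z_k^0|\le\tfrac12 .
\end{equation}
It holds for every H\"older or Dini continuous background, and for every patch whose boundary misses the vortices.

\begin{theorem}\label{thm:main}
Let $\w_0^E\in L^1\cap L^\infty$ satisfy \eqref{H}, and let $(z,\w^E)$ be a solution of \eqref{VW} on $[0,T]$. Then it is the only solution with these data. Moreover, there are $\gamma,\nu_T>0$ such that, for $0<\nu\le\nu_T$ and $0<t\le T$, there are points $\widehat Z_k(t)$ with
\begin{align}
\|\rho_k(t)-\Gamma_{\nu t,\widehat Z_k(t)}\|_{L^1}&\lesssim(\nu t)^\gamma,\label{m1}\\
|\widehat Z_k(t)-z_k(t)|+\|v^{E,\nu}(t)-v^E(t)\|_{L^\infty}&\lesssim\nu^\gamma.\label{m2}
\end{align}
Finally, for $1\le p<\infty$,
\begin{equation}\label{m3}
\sup_{0\le t\le T}\|\w^{E,\nu}(t)-\w^E(t)\|_{L^p}\to0\qquad\text{as }\nu\to0 .
\end{equation}
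\end{theorem}

No rate in \eqref{m3} can hold for all such data. Indeed, for a radial background centered at a single vortex, $\w^{E,\nu}$ solves the heat equation.

\begin{theorem}\label{thm:general}
Let $\w_0^E\in L^1\cap L^\infty$ be arbitrary. Suppose that, for some $d>0$, every solution of \eqref{VW} on an interval $[0,T']\subset[0,T]$ satisfies $|z_j-z_k|\ge2d$ for $j\neq k$. Then \eqref{m1} holds for small $\nu$. Every sequence $\nu_n\to0$ has a subsequence along which, for some solution of \eqref{VW} on $[0,T]$, the left side of \eqref{m2} tends to zero uniformly in $t$ and \eqref{m3} holds.
\end{theorem}

The assumption on $T$ is empty if $N=1$, and it always holds for small $T$. It holds for every $T$ if the $\alpha_k$ have the same sign, by Gronwall's inequality for $\sum\alpha_k|z_k|^2$ and $\sum_{j\ne k}\alpha_j\alpha_k\log|z_j-z_k|$.

\begin{theorem}\label{thm:smooth}
In Theorem~\ref{thm:main}, suppose that $\w_0^E\in C_c^\infty$ vanishes near every $z_k^0$. Then, with $Z_k(t)=\int x\rho_k\,dx$,
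\[
\|\rho_k(t)-\Gamma_{\nu t,Z_k(t)}\|_{L^1}+\|\w^{E,\nu}(t)-\w^E(t)\|_{L^1\cap L^\infty}\lesssim\nu t,
\qquad |Z_k(t)-z_k(t)|\lesssim\nu t^2 .
\]
\end{theorem}

The case $N=1$ of Theorem~\ref{thm:smooth} contains the main theorem of \cite{Ng}. One question remains open. We do not prove uniqueness for bounded backgrounds that violate \eqref{H}, where our stability estimate loses one logarithm. This is why Theorem~\ref{thm:general} involves subsequences.

\subsection{Outline of the proof}

\paragraph{Averaging near a vortex.}
A particle at distance $r$ from a vortex turns at a rate proportional to $\Omega=r^{-2}$. As in \cite{Me}, radial errors must therefore be controlled much more precisely than angular ones. The new point concerns the force exerted on a particle by others at almost the same radius. Such particles overtake one another, and the force before an encounter cancels the force after it, provided that their relative frequency is nearly constant. That proviso is the very estimate we wish to prove, and we close it by a bootstrap over all pairs of particles.

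\paragraph{Energy of a viscous core.}
We use no asymptotic expansion. By \cite{GGL}, each $\rho_k$ is less concentrated than the heat kernel, and so it dissipates energy more slowly. The Gaussian, however, maximizes the energy among such densities. Hence $\rho_k$ is nearly Gaussian if it exchanges little energy with the ambient flow. We show that this exchange is a time derivative up to small terms. Energy defects were used for inviscid confinement in \cite{Me2}, and the quadratic form that appears is Arnold's, studied for the Gaussian in \cite{GS}.

\paragraph{Organization of the paper.}
Section~\ref{sec:stab} proves the stability of \eqref{VW}. Section~\ref{sec:conf} confines the cores, and Section~\ref{sec:energy} estimates their energy. Section~\ref{sec:proof} proves the three theorems. Appendix~\ref{app} contains two auxiliary estimates.

\paragraph{Notation.}
Implicit constants may depend on the data, on $T$, and on a lower bound $d\in(0,1]$ for the distances between vortices. They do not depend on $\nu$ or $t$. We identify $\Rt$ with $\mathbb C$, and write $\eps=\sqrt{\nu t}$, $G=\Gamma_{1,0}$ and $\psi_f=\frac1{2\pi}\log|\cdot|\star f$, so that $K\star f=\nabla^\perp\psi_f$.

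\section{Stability of the vortex--wave system}\label{sec:stab}

\subsection{Approximate solutions}

\begin{definition}\label{def:eta}
Let $0<\eta\le d/2$ and $T'\le T$. An \emph{$\eta$-solution} on $[0,T']$ consists of a $\sigma$-finite space of labels $b$, with measure $db$, and absolutely continuous curves $z_k$ and $X_b$ with the following properties.
\begin{enumerate}
\item[(i)] $z_k(0)=z_k^0$, and $|z_j-z_k|\ge d$ for $j\ne k$.
\item[(ii)] For every $t$, the map $b\mapsto X_b(t)$ sends $db$ to Lebesgue measure.
\item[(iii)] Set $\w_b=\w_0^E(X_b(0))$, $v(t,x)=\int K(x-X_b(t))\w_b\,db$, and $U_k=v+\sum_{j\ne k}\alpha_jK(\cdot-z_j)$. Then $|\dot z_k-U_k(z_k)|\le\eta$, and
\[
\Bigl|\dot X_b-v(X_b)-\sum_j\alpha_jK(X_b-z_j)\Bigr|\le\eta\qquad\text{whenever }\min_j|X_b-z_j|\ge\eta .
\]
\end{enumerate}
\end{definition}

An exact solution whose vortices stay $d$ apart is an $\eta$-solution for every $\eta$. It can be carried by the labels of any other $\eta$-solution, through $\widetilde X_b(t)=\Phi_t(X_b(0))$.

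By Lemma~\ref{lem:BS}, $v$ is bounded and log-Lipschitz. Fix $k$ and put $r_b=|X_b-z_k|$. Since $K(y)\cdot y=0$,
\begin{equation}\label{radial}
|\dot r_b|\lesssim r_b\log(1/r_b)\qquad\text{when }\eta\le r_b\le d/2 .
\end{equation}
Apply this to $\max(r_b,\eta)$. If $r_b\le R$ at some time, with $R\ge\eta$ small, then $r_b(0)\le R^{e^{-CT}}$. Thus \eqref{H} gives, for $\eta\le R\le\frac12$,
\begin{equation}\label{Hprop}
|\w_b-c_k|\lesssim\frac1{\log(1/R)}\qquad\text{if }r_b\le R\text{ at some time}.
\end{equation}
At distance at least $R\ge\eta$ from the vortices, the speed is $O(1+1/R)$. Taking $R=|t-t'|^{1/2}+\eta$, we get
\begin{equation}\label{timecont}
|X_b(t)-X_b(t')|\lesssim|t-t'|^{1/2}+\eta .
\end{equation}

\begin{theorem}\label{thm:stab}
Assume \eqref{H}. There is $\gamma>0$ such that, for small $\eta$, any two $\eta$-solutions with the same labels and with $X_b(0)=\widetilde X_b(0)$ satisfy
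\[
|z_k-\widetilde z_k|+|X_b-\widetilde X_b|\lesssim\eta^\gamma\qquad\text{on }[0,T'].
\]
\end{theorem}

\subsection{The bootstrap on a short time interval}

Let $A$ be a large constant, let $D$ be small depending on $A$, and assume $\eta\le D^{10}$. In this section, implicit constants do not depend on $A$ or $D$. Set
\[
L=\log(1/D),\qquad\mu=AL,\qquad I=[t_0,t_0+1/\mu]\cap[0,T'],\qquad r_0=d/100 .
\]
We say that $\cS(D)$ holds at a given time if, for all $k$ and $b$,
\begin{gather}
|z_k-\widetilde z_k|\le D,\qquad|X_b-\widetilde X_b|\le D,\label{B1}\\
|r_b^{-2}-\widetilde r_b^{\,-2}|\le A\log(1/D)\,D/r_b\qquad\text{whenever }r_b\ge4D.\label{S2}
\end{gather}

\begin{proposition}\label{prop:window}
If $A$ is large enough and $\cS(D/A)$ holds at time $t_0$, then $\cS(D)$ holds on $I$.
\end{proposition}

By \eqref{radial} and \eqref{timecont}, each quantity $r_b+D^5$ varies on $I$ by a factor at most $3/2$. We use this without further comment.

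Fix $k$. A \emph{particle} $a$ is a curve $y_a=X_a-z_k$ or $y_a=\widetilde X_a-\widetilde z_k$, taken from either solution. Write
\[
r_a=|y_a|,\qquad\Omega_a=r_a^{-2},\qquad\beta=\frac{\alpha_k}{2\pi},\qquad\dot y_a=\ii\beta\Omega_ay_a+w_a .
\]
A pair $(a,a')$ is \emph{admissible} if $r:=r_a(t_0)\in[D^4,r_0]$ and $r/10\le r_{a'}(t_0)\le10r$. For an interval $J\subset I$, put
\[
\ell=\ell_J(a,a')=\frac1r\sup_J|y_a-y_{a'}|+\frac Dr+\frac{D^3}{r^3}.
\]
The second bootstrap assumption, on an interval $[t_0,\tau]\subset I$, is
\begin{equation}\label{B2}
\osc_J(\Omega_a-\Omega_{a'})\le\mu\,\ell_J(a,a')
\end{equation}
for every $k$, every admissible pair and every interval $J\subset[t_0,\tau]$.

\begin{proposition}\label{prop:freq}
Suppose that $\cS(D/A)$ holds at $t_0$, and that \eqref{B1} and \eqref{B2} hold on $[t_0,\tau]$. Then, for the same pairs and intervals,
\[
\osc_J(\Omega_a-\Omega_{a'})\lesssim L\,\ell_J(a,a').
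\]
\end{proposition}

We begin the proof with some direct estimates. We have $w_a=U_k(z_k+y_a)-U_k(z_k)+O(\eta)$. By Lemma~\ref{lem:BS} and \eqref{B1}, $|w_a|\lesssim Lr$ and $|w_a-w_{a'}|\lesssim Lr\ell$ on $J$. Therefore
\begin{gather}
\frac d{dt}\log\frac{y_a}{y_{a'}}=\ii\beta(\Omega_a-\Omega_{a'})+O(L\ell),\label{R}\\
|\dot\Omega_a|\lesssim Lr^{-2},\qquad|\dot\Omega_a-\dot\Omega_{a'}|\lesssim Lr^{-2}\ell.\label{triv}
\end{gather}
The last bound proves the proposition when $r\ge r_0/100$. When $r\le D^3$, it follows from $r^{-2}\le\ell$. From now on,
\[
D^3\le r\le r_0/100 .
\]
Since $\ell_J$ increases with $J$, it suffices to bound the increment of $\Omega_a-\Omega_{a'}$ over $J$.

Add the other vortices to the labels, with positions $y_j=z_j-z_k$ and weights $\alpha_j$. Let $m$ be the sum of these atoms and $\w_b\,db$. Below, $b$ denotes a label in the solution containing $a$, and $b'$ the same label in the solution containing $a'$. Put $q=y_a/y_b=e^{\sigma+\ii\theta}$. Then
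\[
y_a\cdot\bigl(K(y_a-y_b)-K(-y_b)\bigr)=\frac1{2\pi}\operatorname{Im}\Bigl(\frac q{q-1}+q\Bigr),
\]
and hence
\begin{equation}\label{Omegadot}
\dot\Omega_a=\int\Omega_a^2F(\sigma,\theta)\,dm(b)+O(\eta r^{-3}),\qquad F=-\frac1\pi\operatorname{Im}\frac{q^2}{q-1}.
\end{equation}
The function $F$ is odd in $\theta$, and the error is $O(\ell)$.

Fix an even smooth cutoff $\chi$, equal to one on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Split $\Omega_a^2F=f^{\rm nr}+f^{\rm res}$, where $f^{\rm res}=\Omega_a^2F\chi(\sigma)$. For a kernel $f$, define
\[
\cI[f]=\int_J\int\bigl(f(y_a,y_b)-f(y_{a'},y_{b'})\bigr)\,dm(b)\,dt .
\]
Proposition~\ref{prop:freq} follows from the next two lemmas. In their proofs, $\Lambda$ is a large constant depending only on the data, $T$ and $d$.

\subsection{Nonresonant interactions}

\begin{lemma}\label{lem:nr}
$|\cI[f^{\rm nr}]|\lesssim L\ell$.
\end{lemma}

\begin{proof}
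Discard the fluid labels that lie within $D^4$ of some vortex at time $t_0$, in either solution. They have measure $O(D^8)$ and $|f^{\rm nr}|\lesssim r^{-3}r_b^{-1}$, so they contribute $O(D^4r^{-3})$. The other labels stay at distance at least $D^4/2$ from the vortices.

We have $|F|\lesssim|q|^2$ for $\sigma\le-\frac12$, and $|F|\lesssim|q|$ for $\sigma\ge\frac12$. In these regions, $|\Omega_a-\Omega_b|$ is comparable to $\min(r_a,r_b)^{-2}$. Let $\Psi(y_a,y_b)$ be the zero-mean primitive of $f^{\rm nr}$ in $\theta$, divided by $\beta(\Omega_a-\Omega_b)$. For $r_a$ comparable to $r$,
\[
|\nabla_{y_a}^p\nabla_{y_b}^n\Psi|\lesssim r^{-p}r_b^{-n}\varphi(r_b),\qquad\varphi(s)=\min(sr^{-3},s^{-2}),\qquad p+n\le2 .
\]
Along the trajectories,
\[
f^{\rm nr}=\frac d{dt}\Psi-R,\qquad R=w_a\cdot\nabla_{y_a}\Psi+w_b\cdot\nabla_{y_b}\Psi .
\]

Let $\pi_b=|X_b-z_j|^{-1}$ if $b$ is a fluid label within $d/2$ of a vortex $z_j$ with $j\ne k$. Let $\pi_b=0$ otherwise. By Lemma~\ref{lem:BS},
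\[
|w_b|\lesssim Lr_b+\pi_b,\qquad|w_b-w_{b'}|\lesssim LD+D\pi_b\pi_{b'} .
\]
Property (ii) and the Cauchy--Schwarz inequality give
\[
\int\varphi(r_b)\,d|m|\lesssim L,\qquad\int\frac{\varphi(r_b)}{r_b}\,d|m|\lesssim\frac1r,\qquad\int\pi_b\,d|m|\lesssim1,\qquad\int\pi_b\pi_{b'}\,d|m|\lesssim L .
\]
Thus $\int|\Psi|\,d|m|\lesssim L$ and $\int|R|\,d|m|\lesssim L^2$. Since $L|J|\le1$, this settles the case $\ell>1/\Lambda$.

Let $\ell\le1/\Lambda$. The labels with $r_b(t_0)\le8D$ have measure $O(D^2)$, and on them $\varphi(r_b)+\varphi(r_{b'})\lesssim Dr^{-3}$. They contribute $O(D^3r^{-3})$. For the remaining labels, $|y_b-y_{b'}|\le2D\le r_b/2$. Passing from $(a,b)$ to $(a',b')$ then changes $\Psi$ and $R$ by at most constant multiples of
\[
\varphi(r_b)\Bigl(\ell+\frac D{r_b}\Bigr)\qquad\text{and}\qquad(L+\pi_b)\varphi(r_b)\Bigl(\ell+\frac D{r_b}\Bigr)+D\pi_b\pi_{b'},
\]
respectively. Their integrals are $O(L\ell)$ and $O(L^2\ell)$, which proves the lemma.
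\end{proof}

\subsection{Resonant interactions}

\begin{lemma}\label{lem:res}
$|\cI[f^{\rm res}]|\lesssim L\ell$.
\end{lemma}

\begin{proof}
Only fluid labels with $|\sigma|\le1$ occur. For them, $(a,b)$ is an admissible pair, and likewise for $(a',b')$.

\smallskip
\noindent\emph{Step 1: decomposition.}
Put $\chi_1=\chi(\sigma)$, and $\chi_h=\chi(\sigma/h)\chi(\theta/h)$ for dyadic $h\le\frac12$, where $\theta\in[-\pi,\pi]$. Then $F\chi(\sigma)=\sum_{h\le1}F_h$, with $F_h=F(\chi_h-\chi_{h/2})$. Each $F_h$ is odd in $\theta$, is supported in $|\sigma|\le h$, $|\theta|\le\pi h$, and satisfies $|\nabla^nF_h|\lesssim h^{-1-n}$. By oddness, its primitive in $\theta$ is supported in the same box.

We have $|\cI[\Omega_a^2F_h]|\lesssim hr^{-2}$. The scales $h\le r^2\min(\ell,1)$ therefore contribute $O(\ell)$ in total, and only $O(L)$ scales remain. For each of them, set
\[
\lambda_0=\frac{\Lambda r^2(h+\ell)}{|J|}.
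\]
Split $\Omega_a^2F_h$ into the \emph{slow piece} $\Omega_a^2F_h\chi(\sigma/\lambda_0)$ and the \emph{fast pieces}
\[
\Omega_a^2F_h\bigl(\chi(\sigma/\lambda)-\chi(2\sigma/\lambda)\bigr),\qquad\lambda=2^n\lambda_0,\quad n\ge1 .
\]
A fast piece vanishes unless $\lambda\le4h$. As $\lambda_0\ge r^2h$, there are $O(\log(1/r))$ of them.

Every piece $f$ is odd in $\theta$, so $\int f(y_a,y_b)\,db=0$ by (ii). We may thus replace $\w_b$ by $\w_b-c_k$, which is $O(1/\log(1/r))$ by \eqref{Hprop}. It remains to prove, for each piece, that
\begin{equation}\label{piece}
\int\Bigl|\int_J\bigl(f(y_a,y_b)-f(y_{a'},y_{b'})\bigr)\,dt\Bigr|\,db\lesssim\ell .
\end{equation}
Indeed, the $O(L\log(1/r))$ pieces then contribute $O(L\ell)$.

If $h\le\Lambda\ell$, we estimate the two terms in \eqref{piece} separately. If $h>\Lambda\ell$, we use the following bounds on $J$, valid for all labels that occur:
\begin{equation}\label{close}
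\Bigl|\log\frac{y_a}{y_{a'}}\Bigr|+\Bigl|\log\frac{y_b}{y_{b'}}\Bigr|\lesssim\ell,\qquad
|\Omega_a-\Omega_{a'}|+|\Omega_b-\Omega_{b'}|\lesssim\frac\ell{|J|}.
\end{equation}
The first follows from \eqref{B1} and $\ell\le1/\Lambda$. For the second, integration of \eqref{R} shows that the mean of $\Omega_a-\Omega_{a'}$ on $J$ is $O(\ell/|J|)$. By \eqref{B2}, its oscillation is at most $\mu\ell\le\ell/|J|$. If $b\neq b'$, the pair $(b,b')$ is admissible, and $\cS(D/A)$ together with \eqref{B2} gives $|\Omega_b-\Omega_{b'}|\lesssim\mu D/r$.

\smallskip
\noindent\emph{Step 2: the slow piece.}
This piece is $O(r^{-4}h^{-1})$. At each time it is supported on labels of measure $O(r^2h\lambda_0)$. Each term in \eqref{piece} is therefore
\[
O(r^{-2}\lambda_0|J|)=O(h+\ell),
\]
which suffices if $h\le\Lambda\ell$.

Let $h>\Lambda\ell$. Since $\sigma=\frac12\log(\Omega_b/\Omega_a)$, \eqref{close} shows that passing to the primed pair changes $r^2\Omega_a$, $\theta$ and $\sigma$ by $O(\ell)$. It also changes $\sigma/\lambda_0$ by $O(\ell/h)$. The difference thus gains a factor $\ell/h$, and \eqref{piece} follows.

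\smallskip
\noindent\emph{Step 3: fast particles move almost freely.}
Fix a fast piece $f$. Define its crossing time and a small parameter by
\[
S=\frac{hr^2}\lambda,\qquad\vartheta=\frac S{|J|}\Bigl(1+\frac\ell h\Bigr)=\frac{\lambda_0}{\Lambda\lambda}\le\frac1\Lambda .
\]
We use the coordinates
\[
P=(P_1,P_2,P_3)=\Bigl(r^2\Omega_a,\ \frac{r^2(\Omega_a-\Omega_b)}\lambda,\ \frac\theta h\Bigr),\qquad P_3\in\mathbb R/(2\pi/h)\mathbb Z .
\]
Here $P_1$ stays in a fixed compact subset of $(0,\infty)$, and $\sigma=\frac12\log(1-\lambda P_2/P_1)$. On the support of $f$, $|P_2|$ is comparable to one. Taking the primitive in $\theta$ and dividing by $\beta P_2$, we obtain
\[
f=r^{-4}h^{-1}\,\beta P_2\,\partial_3\Theta(P),\qquad\|\Theta\|_{C^3}\lesssim1,
\]
where $\Theta$ is supported in $|\sigma|\le1$, $|P_2|\lesssim1$, $|P_3|\le\pi$.

Call a curve \emph{free} if $P_1$ and $P_2$ are constant and $S\dot P_3=\beta P_2$. Cut $J$ into at most $2|J|/S$ intervals $J'$ of length at most $S$. Let $P^b(t)$ be the curve associated with $(a,b)$.

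We claim that, if $P^b$ meets the support of $\Theta$ during $J'$, then on $J'$ it stays within $O(\vartheta)$ of a free curve. To see this, put $n=r^{-1}\sup_{J'}|y_a-y_b|$, so that $\ell_{J'}(a,b)\lesssim n+\ell$. At the meeting time, $|\sigma|+|\theta|\lesssim h$ and $|\Omega_a-\Omega_b|\lesssim h/S$. By \eqref{B2},
\[
|\Omega_a-\Omega_b|\lesssim h/S+\mu(n+\ell)\qquad\text{on }J'.
\]
Integrating \eqref{R} gives $n\lesssim h+\mu S(n+\ell)$, with a constant independent of $\Lambda$. Now $\mu S\le1/\Lambda$ and $\mu S\ell\le\vartheta h$. For large $\Lambda$, we conclude that $n\lesssim h$. Then \eqref{triv}, \eqref{B2} and \eqref{R} give, respectively,
\[
\osc_{J'}P_1\lesssim LS\le\vartheta,\qquad
\osc_{J'}P_2\lesssim\frac{r^2\mu(h+\ell)}\lambda\le\vartheta,\qquad
S\dot P_3=\beta P_2+O(\vartheta).
\]
This proves the claim.

At the start of $J'$, such a label has $r_b$ comparable to $r$ and $|P_2|+|P_3|\lesssim1$. By (ii), these labels have measure $O(r^2h\lambda)$. The same statements hold for the curves $P^{b'}$ associated with $(a',b')$.

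\smallskip
\noindent\emph{Step 4: summation.}
For a continuous curve $P$ on $J'$, define
\[
\mathcal R_\Theta(P)=\frac1S\int_{J'}\beta P_2\,\partial_3\Theta(P)\,dt-\bigl[\Theta(P)\bigr]_{J'},
\]
where the bracket denotes the increment. This functional vanishes on free curves. It is Lipschitz in the uniform norm, with constant $O(\|\Theta\|_{C^2})$. Hence $|\mathcal R_\Theta(P^b)|\lesssim\vartheta$. Moreover,
\begin{equation}\label{telescope}
\int_Jf(y_a,y_b)\,dt=r^{-4}h^{-1}S\Bigl(\bigl[\Theta(P^b)\bigr]_J+\sum_{J'}\mathcal R_\Theta(P^b)\Bigr).
\end{equation}
Each term on the right is supported on labels of measure $O(r^2h\lambda)$, and $r^{-4}h^{-1}S\cdot r^2h\lambda=h$. The norm of \eqref{telescope} in $L^1(db)$ is therefore
\[
O\bigl(h(1+\vartheta|J|/S)\bigr)=O(h+\ell).
\]
This proves \eqref{piece} if $h\le\Lambda\ell$.

Let $h>\Lambda\ell$. Consider a label and an interval $J'$ for which one of the two curves, say $P^b$, meets the support of $\Theta$. By \eqref{close}, the first two components of $P^{b'}-P^b$ are $O(\vartheta\ell/h)$, and the third is $O(\ell/h)$. Applying \eqref{R} to $(a,a')$ and to $(b,b')$ shows that the third oscillates by $O(\vartheta\ell/h)$ on $J'$. Thus, for a constant vector $e=(0,0,e_3)$,
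\[
P^{b'}=P^b+e+O(\vartheta\ell/h),\qquad|e|\lesssim\ell/h .
\]
The function $\Theta_e=\Theta(\cdot+e)-\Theta$ has $C^2$ norm $O(\ell/h)$. Consequently,
\[
\mathcal R_\Theta(P^{b'})-\mathcal R_\Theta(P^b)=\mathcal R_{\Theta_e}(P^b)+O(\vartheta\ell/h)=O(\vartheta\ell/h).
\]
The endpoint terms in \eqref{telescope} differ by $O(\ell/h)$. The previous bound $O(h+\ell)$ thus gains a factor $\ell/h$, which gives \eqref{piece}.
\end{proof}

Condition \eqref{H} was used only in Step~1, to compensate for the number of values of $\lambda$. Without it, the same count gives $L\log(1/r)$, which can be of order $L^2$. The resulting modulus $D\log^2(1/D)$ fails Osgood's condition.

\subsection{Closing the bootstrap}

\begin{proof}[Proof of Proposition~\ref{prop:window}]
Let $[t_0,\tau]\subset I$ be the largest interval on which \eqref{B1} and \eqref{B2} hold. For large $A$, Proposition~\ref{prop:freq} improves \eqref{B2} by a factor two.

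We next improve \eqref{B1}. Since $|\dot z_k-\dot{\widetilde z}_k|\lesssim LD$, we have $|z_k-\widetilde z_k|\lesssim D/A$. Given a label $b$, let $z_k$ be the nearest vortex at time $t_0$, and put $r=r_b(t_0)$.
\begin{itemize}
\item If $r\ge r_0$, then $|\dot X_b-\dot{\widetilde X}_b|\lesssim LD$, and so $|X_b-\widetilde X_b|\lesssim D/A$.
\item If $r\le D/100$, then $r_b$ and $\widetilde r_b$ stay below $D/20$.
\item Otherwise, the two particles with label $b$ form an admissible pair with $\ell\lesssim D/r$. By $\cS(D/A)$ and Proposition~\ref{prop:freq},
\begin{equation}\label{freqdiff}
|\Omega_b-\widetilde\Omega_b|\lesssim LD/r .
\end{equation}
Then \eqref{R} gives $|\log(y_b/\widetilde y_b)|\lesssim D/(Ar)$, and so $|y_b-\widetilde y_b|\lesssim D/A$.
\end{itemize}
Thus \eqref{B1} holds with $D/2$ if $A$ is large. By \eqref{timecont} and \eqref{triv}, both assumptions persist slightly beyond $\tau$, unless $\tau$ is the end of $I$. Hence they hold on $I$.

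Finally, \eqref{S2} follows from \eqref{freqdiff} when $r_b(t_0)\le r_0$. In the other case it follows from \eqref{B1}, since $L$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Set $D_n=A^n\eta^{1/10}$, $L_n=\log(1/D_n)$ and $t_n=\sum_{j=1}^n(AL_j)^{-1}$. The property $\cS(D_0)$ holds at time zero. By induction, $\cS(D_n)$ holds on $[t_{n-1},t_n]\cap[0,T']$ as long as $D_n$ is small. Since $L_{j-1}-L_j=\log A$,
\[
t_n\ge\frac{\log(L_0/L_n)}{A\log A}.
\]
If $t_{n-1}\le T$, it follows that $D_n\le AD_0^{\exp(-TA\log A)}$. For small $\eta$, the induction therefore reaches $T'$ and gives the result.
\end{proof}

\section{Confinement of the concentrated components}\label{sec:conf}

We use two known facts. First, by \cite[Sections~2--3]{GG}, the components of $\w^\nu$ are represented by the fundamental solution of $\partial_t+u^\nu\cdot\nabla-\nu\Delta$. This kernel is positive, has unit mass in each variable, and is bounded by
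\begin{equation}\label{gauss}
C_\nu t^{-1}e^{-|x-y|^2/8\nu t}.
\end{equation}
In particular, $\rho_k$ is a probability density, $\|\w^{E,\nu}(t)\|_{L^p}\le\|\w_0^E\|_{L^p}$, and $\w^{E,\nu}(t)\to\w_0^E$ in $L^1$ as $t\to0$. All components are smooth for $t>0$. The bound \eqref{gauss} justifies the integrations by parts below.

Second, the comparison principle of \cite[Sections~4--5]{GGL} holds for smooth divergence-free drifts. It gives
\begin{equation}\label{dom}
\int\phi(\rho_k(t))\,dx\le\int\phi(\Gamma_{\nu t,0})\,dx\qquad\text{for convex }\phi\ge0\text{ with }\phi(0)=0 .
\end{equation}
Since the masses agree, the sign condition on $\phi$ can be dropped by monotone approximation. In particular,
\[
\rho_k\le\frac1{4\pi\eps^2},\qquad\|\rho_k\|_{L^2}\le\|\Gamma_{\nu t,0}\|_{L^2},\qquad|u^\nu|\lesssim\frac1\eps .
\]

Define
\[
Z_k=\int x\rho_k,\qquad M_k=\int|x-Z_k|^2\rho_k,\qquad U_k=u^\nu-\alpha_kK\star\rho_k .
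\]
The self-interaction cancels by antisymmetry, so
\begin{equation}\label{ZM}
\dot Z_k=\int U_k\rho_k,\qquad\dot M_k=4\nu+2\int(x-Z_k)\cdot U_k\,\rho_k .
\end{equation}
Suppose that the initial distances are at least $2d$. Let $T_\nu\le T$ be the largest time up to which $|Z_j-Z_k|\ge d$ for all $j\neq k$. We work on $(0,T_\nu]$, with $\nu$ small.

Choose a smooth kernel $K_d$ with $|K_d|\le|K|$ and $K_d=K$ for $|x|\ge d/10$. Write $U_k=V_k+E_k$, where
\[
V_k=v^{E,\nu}+\sum_{j\ne k}\alpha_jK_d\star\rho_j,\qquad E_k=\sum_{j\ne k}\alpha_j(K-K_d)\star\rho_j .
\]
The field $V_k$ is bounded and log-Lipschitz, uniformly in $\nu$. Put $\mathcal N_k=\bigcup_{j\ne k}B(Z_j,d/5)$.

\begin{proposition}\label{prop:conf}
There is $\kappa\in(0,1)$ such that
\begin{gather}
\int_{|x-Z_k|>\eps^\kappa}\rho_k\le\eps^{20},\qquad M_k\lesssim\eps^{2\kappa},\qquad|\dot Z_k-V_k(Z_k)|\lesssim\eps^{\kappa/2},\label{conf}\\
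|E_k|\lesssim\eps^9\ \text{ off }\mathcal N_k,\qquad|E_k|\lesssim\eps^{-1}\ \text{ everywhere},\qquad\|E_k\|_{L^1}\lesssim1.\label{Ek}
\end{gather}
Moreover, $\limsup_{t\to0}M_k/(\nu t)\le4$ for each fixed $\nu$.
\end{proposition}

\begin{proof}
By \eqref{gauss}, for small $t$ each $\rho_j$ has mass at most $\eps^{20}$ outside $B(Z_j,d/10)$. We work on the largest interval on which this remains true. There, Lemma~\ref{lem:BS} gives \eqref{Ek}. Hence $\int|E_k|\rho_k\lesssim\eps^9$ and $|\dot Z_k|\lesssim1$.

We drop the index $k$. By \eqref{ZM} and Jensen's inequality,
\[
\dot M\le4\nu+CM\log(2+1/M)+C\eps^{18}.
\]
This and \eqref{gauss} give the limit at $t=0$. Osgood's lemma gives $M\lesssim\eps^{2\kappa_0}$, with $\kappa_0=e^{-CT}$. Since $V$ is bounded in $C^{1/2}$, we also get $|\dot Z-V(Z)|\lesssim\eps^{\kappa_0/2}$.

To improve the tail bound, we use the iteration of \cite{Ma} with moving radii. Fix $t$, and let $\eps=\eps(t)$. Let $R$ solve
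\[
\dot R=C_*R\log(1/R)\quad\text{on }[0,t],\qquad R(t)=\eps^\kappa/2 .
\]
For $0\le l<n$, choose a smooth nondecreasing function of $|x-Z|/R$ that rises from $0$ to $1$ between $1+l/n$ and $1+(l+1)/n$. Call it $\chi_l$, and put $m_l=\int\chi_l\rho$. For $l\geq1$, we have $\chi_{l-1}=1$ on the support of $\nabla\chi_l$.

If $C_*$ is large compared with the log-Lipschitz constant of $V$, then
\[
\partial_t\chi_l+U\cdot\nabla\chi_l\le C\eps^{\kappa_0/2}|\nabla\chi_l| .
\]
After symmetrization, the self-interaction has the kernel
\[
\tfrac12\bigl(\nabla\chi_l(x)-\nabla\chi_l(x')\bigr)\cdot K(x-x').
\]
This kernel is $O_n(R^{-2})$, and it vanishes unless $x$ or $x'$ lies in the support of $\nabla\chi_l$. If $x$ does, it is $O_n(R^{-3}|x'-Z|)$, because $\nabla\chi_l(x)\cdot K(x-Z)=0$. The self-interaction is therefore $O_n(R^{-3}M^{1/2}m_{l-1})$. Diffusion contributes $O_n(\nu R^{-2}m_{l-1})$. Integrating from time zero, we get
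\[
\sup_{[0,t]}m_l\le C_n\eps^{\kappa_0/2}R(0)^{-3}\sup_{[0,t]}m_{l-1}.
\]

Now $R(0)\ge(\eps^\kappa/2)^{\exp(C_*T)}$. Choose $\kappa$ so that $3\kappa e^{C_*T}\le\kappa_0/4$. Each step then gains a factor $C_n\eps^{\kappa_0/4}$. Taking $n$ large and then $\nu$ small, we find that the mass outside $B(Z,\eps^\kappa)$ is at most $\eps^{20}/2$. This closes the continuity argument.
\end{proof}

\section{Energy estimate for the concentrated components}\label{sec:energy}

\subsection{Coercivity of the energy defect}

For a probability density $\varrho$, define
\[
\cE(\varrho)=\frac12\int\psi_\varrho\varrho-\frac12\int\psi_GG,\qquad Q(f,f')=-\int\psi_ff'.
\]

\begin{lemma}\label{lem:coer}
There is $\delta_0>0$ with the following property. Let $\varrho$ be a probability density with finite second moment that satisfies \eqref{dom} with $\nu t=1$. If $\inf_a\|\varrho-\Gamma_{1,a}\|_{L^1}\le\delta_0$, then $\cE(\varrho)\ge0$, and there is $a\in\Rt$ such that, for $n=0,1,2$,
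\begin{equation}\label{coer}
\int(1+|\xi-a|)^n|\varrho-\Gamma_{1,a}|\lesssim\cE(\varrho)^{1/2}\Bigl(\int(1+|\xi-a|)^{2n}\varrho\Bigr)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Choice of the center.}
Suppose that $\|\varrho-\Gamma_{1,a_0}\|_{L^1}\le2\delta_0$. The map $a\mapsto\int\nabla\psi_G(\xi-a)\varrho\,d\xi$ is within $O(\delta_0)$ in $C^1$ of $\nabla(\psi_G\star G)(a_0-a)$. The latter has a nondegenerate zero at $a_0$, so the former has a zero at some $a=a_0+O(\delta_0)$. Translate this point to the origin. Then $g=\varrho-G$ satisfies
\begin{equation}\label{orth}
\int g=0,\qquad\int g\,\nabla\psi_G=0,\qquad\delta:=\|g\|_{L^1}\lesssim\delta_0 .
\end{equation}

\smallskip
\noindent\emph{A convex functional.}
Write $r=|\xi|$. Define $j$ on $[0,G(0)]$ by $j(0)=0$ and $j'(G)=-\psi_G$. Then
\[
j''(G)=\mathsf A(r):=\frac{4(e^{r^2/4}-1)}{r^2}.
\]
Thus $j''$ is decreasing, and $j''(s)\gtrsim s^{-1/2}$. Put $\mathfrak b=j(\varrho)-j(G)-j'(G)g\ge0$ and $\mathcal B=\int\mathfrak b$. By \eqref{dom}, $\int\psi_Gg\ge\mathcal B$. Hence
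\begin{equation}\label{EB}
\cE(\varrho)=\int\psi_Gg-\tfrac12Q(g,g)\ge\mathcal B-\tfrac12Q(g,g).
\end{equation}

Fix a large constant $R_0$, and let $\mathcal T=\{\varrho>e^{R_0-r}\}\subset\{r>R_0\}$. Split $g=g_1+g_2$, where $g_2=g\mathbf 1_{\mathcal T}$, so that $0\le g_2\le\varrho$. Off $\mathcal T$, both $\varrho$ and $G$ are at most $e^{R_0-r}$, and so $\mathfrak b\gtrsim e^{r/2}g^2$. On $\mathcal T$, we have $\varrho/2\ge G(2\sqrt r)\ge G(r)$, and so
\[
\mathfrak b\ge\frac\varrho2\bigl(\psi_G(r)-\psi_G(2\sqrt r)\bigr)\gtrsim\varrho\log r .
\]
Therefore
\begin{equation}\label{split}
\int e^{r/2}g_1^2+\int\log(2+r)\,g_2\lesssim\mathcal B .
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{coer} will follow from $\cE(\varrho)\gtrsim\mathcal B$.

\smallskip
\noindent\emph{Compactness.}
We have $\|g\|_{L^2}\lesssim\delta^{1/2}$ and $\|g_2\|_{L^1}\lesssim\min(\delta,\mathcal B)$. Also,
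\[
\bigl|\log|\xi-\xi'|\bigr|\le\log(2+|\xi|)+\log(2+|\xi'|)+\log^-|\xi-\xi'| .
\]
Together with \eqref{split}, these bounds give $Q(g,g)=Q(g_1,g_1)+O(\delta^{1/2}\mathcal B)$.

Suppose that the lemma fails. By \eqref{EB}, there is then a sequence with $\delta\to0$, $\mathcal B>0$ and $\liminf Q(g,g)/(2\mathcal B)\ge1$. By \eqref{split}, a subsequence of $g_1/\sqrt{\mathcal B}$ converges weakly to some $f$ in $L^2(e^{r/2}d\xi)$. The form $Q$ is Hilbert--Schmidt on this space, so $Q(f,f)\ge2$. Since $\|g_2\|_{L^1}=o(\sqrt{\mathcal B})$, the function $f$ satisfies the two orthogonality conditions in \eqref{orth}.

Fix a ball and a small $\tau>0$. In the ball, outside a set whose measure tends to zero, we have $g=g_1$ and $|g|\le\tau$. There, $\mathfrak b\ge\frac12(\mathsf A-o_\tau(1))g_1^2$. Weak lower semicontinuity now gives $\int\mathsf Af^2\le2$, after we let $\tau\to0$ and enlarge the ball. This contradicts Lemma~\ref{lem:arnold}.
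\end{proof}

\subsection{The modulated energy}

Fix $k$ and drop it from the notation. Let $\varrho(t,\xi)=\eps^2\rho(t,Z+\eps\xi)$. By scaling,
\[
\cE(t):=\cE(\varrho(t))=\frac12\int\psi_\rho\rho-\frac12\int\psi_{\Gamma_{\nu t,0}}\Gamma_{\nu t,0}.
\]
Inequality \eqref{dom} with $\phi(s)=s\log s$ gives $\int\varrho\log(\varrho/G)\le M/(4\nu t)-1$. By Proposition~\ref{prop:conf} and the Csisz\'ar--Kullback inequality, $\varrho(t)\to G$ in $L^1$ as $t\to0$. Since $\varrho$ and its second moment are bounded, we also have $\cE(t)\to0$.

Let $s(t)$ be either $\nu t$ or $(\nu t)^{\kappa/4}$. Put
\[
\Gamma=\Gamma_{s,Z},\qquad g=\rho-\Gamma,\qquad\zeta=\w^\nu-\alpha\rho,\qquad W=\int\zeta\psi_g,\qquad\mathfrak q=\int|x-Z|^2|g|+\eps^7 .
\]
The function $g$ has zero mass and zero first moments, and $U=K\star\zeta$. Normalizing $\psi_\zeta$ to vanish at $Z$, we have $W=\int\psi_\zeta g$. The field $U$ is bounded on $B(Z,d/2)$ and is $O(1/\eps)$ everywhere. By \eqref{conf},
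\begin{equation}\label{Wcrude}
|W|\lesssim s^{1/2},\qquad\mathfrak q\lesssim s .
\end{equation}

\begin{lemma}\label{lem:energy}
Define
\[
\mathcal F(f)=\int f\Bigl[(\alpha K\star\Gamma+V-\dot Z)\cdot\nabla\psi_g+2\nu\rho-(\nu+\dot s)\Gamma\Bigr]dx .
\]
Then
\begin{equation}\label{energy}
\cE(t)\lesssim|W(t)|+\int_0^t\bigl(|\mathcal F(\w^{E,\nu})|+\mathfrak q\bigr)\,dt'+\eps^7 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{dom},
\[
\dot\cE=\nu\bigl(\|\rho\|_{L^2}^2-\|\Gamma_{\nu t,0}\|_{L^2}^2\bigr)+\int\rho\,U\cdot\nabla\psi_\rho\le\int\rho\,U\cdot\nabla\psi_\rho .
\]
The equations for $\zeta$, $\rho$ and $\Gamma$ give
\[
\dot W=\int\zeta\,u^\nu\cdot\nabla\psi_g+\int\nabla\psi_\zeta\cdot(u^\nu\rho-\dot Z\,\Gamma)+\int\zeta\bigl(2\nu\rho-(\nu+\dot s)\Gamma\bigr).
\]
Here $u^\nu\cdot\nabla\psi_\zeta=-\alpha U\cdot\nabla\psi_\rho$. By \eqref{ZM}, $\dot Z$ is orthogonal to $\int\rho\nabla\psi_\zeta$, and so
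\[
-\dot Z\cdot\int\Gamma\nabla\psi_\zeta=\dot Z\cdot\int g\nabla\psi_\zeta=-\dot Z\cdot\int\zeta\nabla\psi_g .
\]
The exchange terms cancel, and we obtain
\begin{equation}\label{identity}
\frac d{dt}\Bigl(\cE+\frac W\alpha\Bigr)\le\frac1\alpha\int\zeta\Bigl[(u^\nu-\dot Z)\cdot\nabla\psi_g+2\nu\rho-(\nu+\dot s)\Gamma\Bigr].
\end{equation}

Let $g^{\rm in}$ be the restriction of $g$ to $B(Z,d/10)$. By \eqref{conf}, Lemma~\ref{lem:BS} and Taylor's formula,
\begin{equation}\label{far}
\|\nabla\psi_{g-g^{\rm in}}\|_{L^\infty}\lesssim\eps^9,\qquad
|\nabla\psi_{g^{\rm in}}|+|\nabla^2\psi_{g^{\rm in}}|\lesssim\mathfrak q\quad\text{for }|x-Z|\ge d/2 .
\end{equation}

Consider first the part $\w^{E,\nu}$ of $\zeta$. Since $(K\star g)\cdot\nabla\psi_g=0$, we may replace $u^\nu$ by $\alpha K\star\Gamma+V+E$. The term containing $E$ is $O(\mathfrak q)$, by \eqref{Ek} and \eqref{far}. The rest is $\mathcal F(\w^{E,\nu})$.

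Consider next a core $\rho_j$ with $j\ne k$. Let $\rho_j^{\rm in}$ be its restriction to $B(Z_j,d/10)$. Replacing $\rho_j$ and $g$ by $\rho_j^{\rm in}$ and $g^{\rm in}$ in the transport term costs $O(\eps^8)$. On that ball, $u^\nu=\alpha_jK\star\rho_j^{\rm in}+O(1)$. The bounded part contributes $O(\mathfrak q)$. So does the other part, by symmetrization and the Hessian bound in \eqref{far}. Finally, $\int\rho_j(\rho+\Gamma)\lesssim\eps^{18}$.

Integrating \eqref{identity} from $t=0$, where $\cE$ and $W$ vanish, proves the lemma.
\end{proof}

For a vector field $\mathsf F$, we have
\begin{equation}\label{dual}
\int\mathsf F\cdot\nabla\psi_g=\int\phi_{\mathsf F}\,g,\qquad\phi_{\mathsf F}(x')=\frac1{2\pi}\int\mathsf F(x)\cdot\frac{x-x'}{|x-x'|^2}\,dx .
\end{equation}
By Lemma~\ref{lem:BS}, $\|\phi_{\mathsf F}\|_{C^{1/2}}\lesssim\|\mathsf F\|_{L^1\cap L^\infty}$.

\begin{proposition}\label{prop:oseen}
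For $0<t\le T_\nu$, there are points $\widehat Z_k(t)$ such that
\[
\|\rho_k-\Gamma_{\nu t,\widehat Z_k}\|_{L^1}\lesssim\eps^{\kappa/16},\qquad|\widehat Z_k-Z_k|\lesssim\eps^\kappa .
\]
\end{proposition}

\begin{proof}
Take $s=\eps^{\kappa/2}$. We estimate the terms of $\mathcal F(\w^{E,\nu})$.

The field $\mathsf F=\w^{E,\nu}K\star\Gamma$ is tangent to the circles centered at $Z$. In \eqref{dual}, we may therefore replace $g$ by $\rho-\delta_Z$. Since $\|\mathsf F\|_{L^1\cap L^\infty}\lesssim s^{-1/2}$, this term is
\[
O(s^{-1/2}M^{1/4})=O(s^{1/2}).
\]
The field $\mathsf F=\w^{E,\nu}(V-\dot Z)$ is bounded in $L^1\cap L^\infty$. It contributes $O(\int|x-Z|^{1/2}|g|)=O(s^{1/4})$. The remaining terms are $O(\nu+\dot s)$.

By \eqref{Wcrude} and \eqref{energy}, $\cE(t)\lesssim s^{1/4}=\eps^{\kappa/8}$. The distance $\inf_a\|\varrho(t)-\Gamma_{1,a}\|_{L^1}$ is continuous in $t$ and tends to zero with $t$. As long as it is at most $\delta_0$, Lemma~\ref{lem:coer} bounds it by $C\eps^{\kappa/16}$. For small $\nu$, it therefore never reaches $\delta_0$. This proves the first estimate. The second follows from the first and \eqref{conf}.
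\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{The viscous flow as an approximate solution}

\begin{lemma}\label{lem:approx}
Let $\eta=\nu^{\kappa/10}$. For small $\nu$, there is an $\eta$-solution on $[0,T_\nu]$ whose vortices are the $Z_k$ and whose velocity satisfies $\|v-v^{E,\nu}\|_{L^\infty}\lesssim\eta^2$.
\end{lemma}

\begin{proof}
Let $B$ be a planar Brownian motion, and put $\mathsf W_t=\sqrt{2\nu}B_t$. For each path and each $x\in\Rt$, solve backward in time
\[
\dot X=u^\nu(t,X+\mathsf W_t),\qquad X(T_\nu)=x .
\]
For $t>0$ the field is smooth in space, divergence free and $O(1/\sqrt{\nu t})$. Thus $X$ extends to an absolutely continuous curve on $[0,T_\nu]$, and $x\mapsto X(t)$ preserves Lebesgue measure for every $t\ge0$.

The curves $X+\mathsf W$ form the stochastic flow of $u^\nu$. Use the usual representation of $\w^{E,\nu}(t)$ in terms of $\w^{E,\nu}(t')$, and let $t'\to0$. This gives
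\[
v^{E,\nu}(t,y)=\mathbb E\int K\bigl(y-X(t)-\mathsf W_t\bigr)\,\w_0^E(X(0))\,dx .
\]
Take as labels the pairs formed by $x$ and a path, with Wiener measure conditioned on $\sup_{[0,T]}|\mathsf W|\le\eta^4$. By Doob's inequality, the excluded paths have probability $O(\nu\eta^{-8})=O(\eta^2)$. Lemma~\ref{lem:BS} then gives the bound on $v-v^{E,\nu}$.

Properties (i) and (ii) of Definition~\ref{def:eta} are clear. Since $\eps^\kappa\lesssim\eta^5$, \eqref{conf} gives
\[
|K\star\rho_k(y)-K(y-Z_k)|\lesssim\eta^3\qquad\text{for }|y-Z_k|\ge\eta/2 .
\]
In this region, a displacement of size $\eta^4$ changes $K(y-Z_k)$ by $O(\eta^2)$. Together with the last bound in \eqref{conf}, this shows that both errors in (iii) are $O(\eta^2)$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:general}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Two solutions on a common compact interval are $\eta$-solutions for every small $\eta$, for a suitable $d$. By Theorem~\ref{thm:stab}, they coincide.

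Choose $d$ so that $|z_j-z_k|\ge2d$ on $[0,T]$. Compare the exact solution with the $\eta$-solution of Lemma~\ref{lem:approx}. By Theorem~\ref{thm:stab} and Lemma~\ref{lem:BS}, for some $\gamma>0$,
\[
|Z_k-z_k|+\|v^{E,\nu}-v^E\|_{L^\infty}\lesssim\nu^\gamma\qquad\text{on }[0,T_\nu].
\]
Hence $T_\nu=T$ for small $\nu$. After decreasing $\gamma$, Proposition~\ref{prop:oseen} gives \eqref{m1} and \eqref{m2}.

Taking the curl, we see that $\w^{E,\nu}(t)$ converges weakly in $L^2$ to $\w^E(t)$, uniformly in $t$. The family $\{\w^E(t)\}$ is compact in $L^1\cap L^2$, and $\|\w^{E,\nu}(t)\|_{L^p}\le\|\w^E(t)\|_{L^p}$ for all $p$. Therefore, uniformly in $t$,
\[
\|\w^{E,\nu}-\w^E\|_{L^2}^2\le2\int(\w^E-\w^{E,\nu})\,\w^E\to0 .
\]
For every ball $\mathsf B$, the inequality between the $L^1$ norms gives
\[
\|\w^{E,\nu}\|_{L^1(\mathsf B^c)}\le\|\w^E\|_{L^1(\mathsf B^c)}+\|\w^{E,\nu}-\w^E\|_{L^1(\mathsf B)}.
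\]
The convergence thus holds in $L^1$, and \eqref{m3} follows by interpolation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Sections~\ref{sec:conf} and~\ref{sec:energy}, Lemma~\ref{lem:approx}, and the bounds \eqref{radial} and \eqref{timecont} do not use \eqref{H}.

Let $\nu_n\to0$, and consider the approximate solutions of Lemma~\ref{lem:approx}. Their vortex paths are uniformly Lipschitz. By Lemma~\ref{lem:BS} and \eqref{timecont}, their velocities $v^n$ are uniformly bounded, log-Lipschitz in $x$, and equicontinuous in $t$ up to an error tending to zero. Extend all of these by constants after $T_{\nu_n}$. Along a subsequence, $T_{\nu_n}\to T'>0$, $Z_k\to z_k$ uniformly, and $v^n\to v$ locally uniformly. On $[0,T']$, the $z_k$ solve the second equation of \eqref{VW} with $v$ in place of $v^E$.

By \eqref{radial}, trajectories that start away from the vortices stay away from them. In that region, the field $v+\sum\alpha_kK(\cdot-z_k)$ is log-Lipschitz and divergence free. It therefore has a measure-preserving flow $\Phi_t$. Osgood's lemma gives
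\[
X_b^n(t)-\Phi_t(X_b^n(0))\to0,
\]
uniformly for $X^n_b(0)$ in compact subsets of $\Rt\setminus\{z_1^0,\dots,z_N^0\}$. Hence $v=K\star(\w_0^E\circ\Phi_t^{-1})$, and the limit solves \eqref{VW} on $[0,T']$.

If $T_{\nu_n}<T$ infinitely often, two limiting vortices would be at distance $d$ at time $T'$, contrary to the hypothesis. So $T_\nu=T$ for small $\nu$, and Proposition~\ref{prop:oseen} gives \eqref{m1}. Strong convergence of the background follows as in the preceding proof. It implies uniform convergence of the velocities.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:smooth}}

\begin{proof}
\emph{Step 1: the regular part.}
By \eqref{radial}, the support of $\w^E(t)$ stays away from the vortices. Thus $\w^E$ is smooth and compactly supported on $[0,T]$. Decrease $d$ so that this support is at distance at least $2d$ from the $z_k$. By the proof of Theorem~\ref{thm:main}, it is then at distance at least $d$ from the $Z_k$.

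Let $u$ be the limiting total velocity. The error $e=\w^{E,\nu}-\w^E$ solves
\[
\partial_te+u^\nu\cdot\nabla e-\nu\Delta e=\nu\Delta\w^E-(u^\nu-u)\cdot\nabla\w^E,\qquad e(0)=0 .
\]
Set
\[
Y=\|e\|_{L^1\cap L^\infty}+\sum_k\bigl(|Z_k-z_k|+M_k\bigr).
\]
Since $Z_k$ is the center of mass, Taylor's formula gives $K_d\star\rho_k=K_d(\cdot-Z_k)+O(M_k)$. By \eqref{conf}, $|u^\nu-u|\lesssim Y+\eps^9$ on the support of $\w^E$.

Write $V_k=V_k^0+K\star e$, where $V_k^0$ is bounded in $C^2$. Then \eqref{ZM} gives
\[
|\dot Z_k-\dot z_k|\lesssim Y+\eps^9,\qquad\dot M_k\lesssim\nu+Y+\eps^9 .
\]
By Duhamel's formula, $Y(t)\lesssim\nu t+\int_0^tY$. Hence $Y\lesssim\eps^2$, and then $|Z_k-z_k|\lesssim\nu t^2$.

\smallskip
\noindent\emph{Step 2: the energy.}
Fix $k$ and use Lemma~\ref{lem:energy} with $s=\nu t$. Put
\[
\mathfrak m_n=\int(1+|\xi|)^n|\varrho-G|\,d\xi,\qquad\mathfrak M(t)=\sup_{0<t'\le t}\int(1+|\xi|^4)\varrho(t')\,d\xi .
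\]
By \eqref{gauss}, $\mathfrak M$ is finite.

The proof of Proposition~\ref{prop:oseen} shows that Lemma~\ref{lem:coer} applies. By Step~1, the second moment of $\varrho$ is bounded, and hence so is the center $a$ in that lemma. Since $\int\xi\varrho=0$, \eqref{coer} with $n=1$ gives $|a|\lesssim\cE^{1/2}$. Consequently,
\begin{equation}\label{mn}
\mathfrak m_1\lesssim\cE^{1/2},\qquad\mathfrak m_2\lesssim(\cE\,\mathfrak M)^{1/2}.
\end{equation}

We claim that
\begin{equation}\label{sharp}
\mathfrak q+|W|+|\mathcal F(\w^{E,\nu})|\lesssim\eps^2\mathfrak m_2+\eps^7 .
\end{equation}
For $\mathfrak q$, this is the definition. For $W=\int\psi_\zeta g$, note that $|U-V^0(Z)|\lesssim|x-Z|+\eps^2$ on $B(Z,d/2)$. The bound follows because $g$ annihilates affine functions, and its tail is controlled by \eqref{conf}.

Next, $|\mathcal F(\w^E)|\lesssim\mathfrak q$ by \eqref{far}. In $\mathcal F(e)$, the field $\mathsf F=e\,K\star\Gamma$ is $O(\eps/(1+|\xi|))$. For $x'=Z+\eps\xi'$, it follows that
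\[
|\phi_{\mathsf F}(x')-\phi_{\mathsf F}(Z)|\lesssim\eps^2\int\frac{|\xi'|\,d\xi}{|\xi|\,|\xi-\xi'|\,(1+|\xi|)}\lesssim\eps^2(1+|\xi'|).
\]
By \eqref{dual}, this term is $O(\eps^2\mathfrak m_1)$. The other terms of $\mathcal F(e)$ are $O(\|e\|_{L^1\cap L^\infty}\|g\|_{L^1})$. This proves \eqref{sharp}.

Combining \eqref{energy}, \eqref{mn} and \eqref{sharp}, and taking the supremum in time, we obtain
\begin{equation}\label{E4}
\cE(t)\lesssim\eps^4\,\mathfrak M(t).
\end{equation}

\smallskip
\noindent\emph{Step 3: the fourth moment.}
Let $y=x-Z$ and $M^{(4)}=\int|y|^4\rho$. In its time derivative, the self-interaction is a constant multiple of $\iint H\rho\rho'$, where
\[
H(y,y')=\frac{(|y|^2-|y'|^2)\;y\cdot y'^\perp}{|y-y'|^2},\qquad|H|\le2|y||y'| .
\]
The kernel $H$ has zero angular mean in each variable. We may therefore replace both copies of $\rho$ by $g$. By \eqref{mn} and \eqref{E4}, the self-interaction is
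\[
O(\eps^2\mathfrak m_1^2)=O(\eps^6\mathfrak M).
\]
Off $\mathcal N_k$ we have $|U-\dot Z|\lesssim|y|+\eps^2$, and $\mathcal N_k$ contributes $O(\eps^{19})$. Thus
\[
\dot M^{(4)}\lesssim\nu\eps^2+M^{(4)}+\eps^6\mathfrak M .
\]
Gronwall's inequality gives $\mathfrak M\lesssim1+\eps^2\mathfrak M$. For small $\nu$, we conclude that $\mathfrak M\lesssim1$. Then \eqref{mn} and \eqref{E4} give $\|\rho-\Gamma_{\nu t,Z}\|_{L^1}\le\mathfrak m_1\lesssim\nu t$.
\end{proof}

\appendix
\section{Biot--Savart estimates and Arnold's quadratic form}\label{app}

\begin{lemma}\label{lem:BS}
For $f\in L^1\cap L^\infty$, one has $\||K|\star|f|\|_{L^\infty}\lesssim\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2}$. Suppose that $b\mapsto Y_b$ and $b\mapsto Y_b'$ send $db$ to Lebesgue measure, and that $|x-x'|+\sup_b|Y_b-Y_b'|\le\delta$. Then
\[
\int|K(x-Y_b)-K(x'-Y_b')|\,|f_b|\,db\lesssim\|f\|_{L^1\cap L^\infty(db)}\,\delta\log(2+1/\delta).
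\]
\end{lemma}

\begin{proof}
For the first bound, split the kernel at radius $(\|f\|_{L^1}/\|f\|_{L^\infty})^{1/2}$. For the second, the labels with $|x-Y_b|\le2\delta$ contribute $O(\delta\|f\|_{L^\infty})$ to each term. On the other labels, use
\[
|K(p)-K(p')|=\frac{|p-p'|}{2\pi|p||p'|}\lesssim\frac\delta{|p|^2},
\]
and split the integral at $|p|=1$.
\end{proof}

The next lemma is a form of the coercivity result in \cite{GS}. We include a proof for our orthogonality conditions.

\begin{lemma}\label{lem:arnold}
Suppose that $0<\int\mathsf Af^2<\infty$, $\int f=0$ and $\int f\nabla\psi_G=0$. Then $Q(f,f)<\int\mathsf Af^2$.
\end{lemma}

\begin{proof}
Both forms are diagonal in the angular modes. On the mode $n\ge1$, the compact self-adjoint operator $f\mapsto-\psi_f/\mathsf A$ on $L^2(\mathsf A\,d\xi)$ acts through the positive kernel
\[
\frac1{2n\,\mathsf A(r)}\Bigl(\frac{\min(r,r')}{\max(r,r')}\Bigr)^n .
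\]
Since $\nabla\psi_G=-\mathsf A\nabla G$, the positive function $-G'(r)$ is an eigenfunction for $n=1$, with eigenvalue one. By the Perron--Frobenius theorem, this eigenvalue is the largest, and it is simple. The hypothesis says that $f$ is orthogonal to $\nabla G$, so the inequality is strict on this mode. For $n\ge2$, the kernel is at most half of the kernel for $n=1$.

For radial $f$, put $x=r^2/4$ and $\mathsf m(x)=\int_{|\xi|<r}f$. Then $\mathsf m(0)=\mathsf m(\infty)=0$, $\mathsf A=(e^x-1)/x$, and
\[
4\pi Q(f,f)=\int_0^\infty\frac{\mathsf m^2}x\,dx,\qquad4\pi\int\mathsf Af^2=\int_0^\infty\mathsf A\,\mathsf m'^2\,dx .
\]
The positive function $\mathsf m_0=xe^{-x}$ satisfies
\[
-(\mathsf A\mathsf m_0')'=e^{-x}+\frac{1-(1+x)e^{-x}}{x^2}>\frac{\mathsf m_0}x .
\]
Expanding $\int\mathsf A(\mathsf m'-\mathsf m\mathsf m_0'/\mathsf m_0)^2\ge0$ gives
\[
\int_0^\infty\mathsf A\mathsf m'^2\,dx\ge\int_0^\infty\frac{-(\mathsf A\mathsf m_0')'}{\mathsf m_0}\,\mathsf m^2\,dx,
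\]
first for compactly supported $\mathsf m$ and then by density. The strict inequality follows.
\end{proof}

\end{document}
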